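\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\subjclass[2020]{46J10, 46J20, 46H20, 46E15}
\title[Spectral synthesis in uniform algebras]{Spectral synthesis fails in\\ every nontrivial uniform algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that if every closed ideal of a uniform algebra on a compact space $X$ is an intersection of maximal ideals, then the algebra is $C(X)$. In fact, every nontrivial uniform algebra contains a function whose powers generate distinct closed ideals and satisfy Cauchy inequalities on discs that shrink as slowly as one pleases. This is sharp. Furthermore, every approximately amenable uniform algebra is trivial, and the dual of every nontrivial uniform algebra contains an isometric copy of $L^1/H^1_0$ complemented by a projection of norm one.
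\end{abstract}

\maketitle

\section{Introduction}

A uniform algebra on a compact space $X$ is called \emph{nontrivial} if it is not all of $C(X)$. It was once hoped that nontriviality could always be traced to some form of analyticity, but the candidates have been eliminated one after another. Stolzenberg \cite{Stolzenberg} found a nontrivial polynomial hull with no analytic discs. Cole \cite{Cole} found a nontrivial uniform algebra for which every point of the maximal ideal space is a peak point, so that all Gleason parts are trivial and all point derivations vanish. Nor does it help to limit the number of generators. Cole, Ghosh, and Izzo \cite{CGI} obtained a nontrivial hull in $\C^3$ with only one-point parts, and Izzo \cite{Izzo} obtained a doubly generated algebra with dense invertibles and with a one-point part off its Shilov boundary. These examples lead one to ask what feature of the analytic functions, if any, is common to \emph{all} nontrivial uniform algebras.

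A natural place to look is the ideal structure. In the disc algebra, the functions $z$ and $z^2$ have the same zeros but generate different closed ideals. In $C(X)$, on the other hand, every closed ideal is an intersection of maximal ideals, a property known as \emph{spectral synthesis}. Whether a nontrivial uniform algebra can have spectral synthesis is a long-standing question; see Feinstein and Somerset \cite{FS1,FS2}. There are examples that come close. McKissick \cite{McKissick} constructed a nontrivial normal uniform algebra, and Feinstein \cite{Feinstein} constructed one that is strongly regular, which means that synthesis holds at every point. (For recent examples of related kinds see \cite{Izzo-cheese,FI}.) In the opposite direction, Wilken \cite{Wilken} proved that a strongly regular uniform algebra on an interval is trivial, and \cite{FS1} exhibits a particular strongly regular uniform algebra in which synthesis fails. The main purpose of this paper is to settle the question in general.

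\begin{theorem}\label{synthesis}
Every nontrivial uniform algebra $A$ contains a function $f$ such that the closed ideals $\overline{f^nA}$, $n=1,2,\ldots$, are all distinct. Consequently, a uniform algebra on $X$ has spectral synthesis if and only if it is $C(X)$.
\end{theorem}

This is the analogue for uniform algebras of Malliavin's theorem \cite{Malliavin} that synthesis fails in $L^1(G)$ for every noncompact locally compact abelian group $G$. Nothing is assumed about $X$, about regularity, or about the number of generators. The theorem applies in particular to the algebras of Cole and Feinstein, where the failure of synthesis cannot be detected by a point derivation.

From Theorem~\ref{synthesis} we will deduce that every nontrivial uniform algebra carries a counterpart of the coordinate function on the unit circle.

\begin{theorem}\label{inner}
Let $A$ be a nontrivial uniform algebra on $X$. Then there exist a probability measure $m$ on $X$, a Borel function $\theta$ with $|\theta|=1$, and functions $h_k\in A$ with $\|h_k\|\leq 1$, such that $h_k\to\theta$ in $L^2(m)$ and
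\[ \int \theta g\,dm=0\quad\hbox{for every } g\in A. \]
\end{theorem}

This leads in turn to the sharp form of Theorem~\ref{synthesis}. Inequality (\ref{cauchy-ineq}) below is Cauchy's inequality for the leading Taylor coefficient on a disc of radius $r_n$, with $f$ in the role of the variable.

\begin{theorem}\label{cauchy}
Let $A$ be a nontrivial uniform algebra, and let $\{r_n\}_{n=1}^\infty$ be any sequence in $(0,1)$ that tends to zero. Then there exists $f\in A$ with $\|f\|=1$ such that
\begin{equation}\label{cauchy-ineq}
\|f^n-f^{n+1}g\|\geq r_n^n\quad\hbox{for all $g\in A$ and all $n\geq 1$.}
\end{equation}
If $A$ is normal, then no $f\in A$ satisfies {\rm(\ref{cauchy-ineq})} for a positive sequence $\{r_n\}$ that does not tend to zero.
\end{theorem}

Thus Cauchy inequalities on a fixed disc can fail, but they never fail on discs that shrink, however slowly.

For normal algebras we can say exactly where synthesis breaks down.

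\begin{corollary}\label{local}
Let $A$ be a normal uniform algebra on $X$. A point $x\in X$ belongs to the essential set for $A$ if and only if every neighborhood of $x$ contains a compact set that is not a set of synthesis.
\end{corollary}

Sheinberg \cite{Sheinberg} proved that every amenable uniform algebra is trivial. The next corollary extends his theorem to the weaker notion of amenability introduced by Ghahramani and Loy \cite{GL}.

\begin{corollary}\label{amenable}
Every approximately amenable uniform algebra is trivial.
\end{corollary}

The last corollary concerns the dual and the bidual. Here $L^1$ and $H^1_0$ are the usual spaces on the unit circle.

\begin{corollary}\label{bidual}
Let $A$ be a nontrivial uniform algebra.
\begin{enumerate}
\item[(a)] The dual space $A^*$ contains an isometric copy of $L^1/H^1_0$ that is the range of a projection of norm one.
\item[(b)] The invertible elements of $A^{**}$ are not dense in $A^{**}$.
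\item[(c)] Some point of the maximal ideal space of $A^{**}$ is not a generalized peak point.
\end{enumerate}
\end{corollary}

Since $L^1/H^1_0$ is not isomorphic to a complemented subspace of an $L^1$-space (see \cite{Pelczynski}), part (a) sharpens the theorem of Kislyakov \cite{Kislyakov} that a nontrivial uniform algebra on $X$ is uncomplemented in $C(X)$. Neither (b) nor (c) holds when $A=C(X)$. Hence the peak point conjecture becomes true on passing to the bidual, and the dense invertibles found in \cite{DalesF,Izzo} never survive that passage. We do not know whether the bidual of a nontrivial uniform algebra must have a nontrivial Gleason part.

Definitions and a few standard facts are collected in Section~2. Section~3 contains the proofs.

\section{Preliminaries}

Throughout, $X$ is a compact Hausdorff space and $A$ is a \emph{uniform algebra} on $X$, that is, a point-separating, uniformly closed, unital subalgebra of $C(X)$. We write $\|f\|$ for the supremum of $|f|$ over $X$, and $\|f\|_Y$ for the supremum over a subset $Y$ (zero if $Y$ is empty). A \emph{measure} is a regular complex Borel measure, $\|\mu\|$ is its total variation, and $\mu\perp A$ means that $\int g\,d\mu=0$ for all $g\in A$. We use the convention $1/0=\infty$, so the condition $\int|f|^{-1}\,d|\mu|<\infty$ includes the condition that the zero set of $f$ is $|\mu|$-null.

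The algebra $A$ is \emph{normal} if $X$ is its maximal ideal space and for each pair of disjoint closed subsets of $X$ some function in $A$ is $0$ on the first and $1$ on the second. In that case, for a closed set $E$, let $I(E)$ be the ideal of functions in $A$ that vanish on $E$, and let $J(E)$ be the ideal of those that vanish on a neighborhood of $E$. The set $E$ is a \emph{set of synthesis} if $J(E)$ is dense in $I(E)$.

The \emph{essential set} for $A$ is the closure of the union of the supports of the measures $\mu\perp A$. By the Hahn--Banach theorem, every continuous function that vanishes on the essential set belongs to $A$.

A point $x$ of the maximal ideal space of a uniform algebra is a \emph{generalized peak point} if $\{x\}$ is an intersection of peak sets. Then for each compact set $K$ not containing $x$, some function in the algebra equals $1$ at $x$ and has modulus less than $1$ on $K$.

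The algebra $A$ is \emph{approximately amenable} if for every bounded derivation $D$ from $A$ into a dual Banach $A$-bimodule there is a net $\{T_\alpha\}$ in the bimodule such that $a\cdot T_\alpha-T_\alpha\cdot a\to D(a)$ in norm for each $a\in A$. The net is not required to be bounded.

With the Arens product, $C(X)^{**}$ is a commutative $C^*$-algebra, and $A^{**}$ is the closed subalgebra consisting of the elements that annihilate every measure $\mu\perp A$. Thus $A^{**}$ is a uniform algebra on its maximal ideal space. For a positive measure $m$ on $X$, the adjoint of the inclusion of $L^1(m)$ in the space of measures is a unital $*$-homomorphism $\pi_m\colon C(X)^{**}\to L^\infty(m)$. See \cite{Dales} for background on biduals.

Let $A(\mathbb D)$ denote the disc algebra. By the F.~and M.~Riesz theorem, $A(\mathbb D)^*$ is the $\ell^1$-direct sum of $L^1/H^1_0$ and the space of singular measures on the unit circle $\T$.

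We will need three lemmas, all standard. For the first see \cite[Section~II.8]{Gamelin}.

\begin{lemma}\label{transform}
Let $\nu$ be a compactly supported measure on $\C$. Then the integral $\int|\zeta-\lambda|^{-1}\,d|\nu|(\zeta)$ is finite for almost every $\lambda\in\C$ with respect to area. If $\int(\zeta-\lambda)^{-1}\,d\nu(\zeta)=0$ for almost every $\lambda$, then $\nu=0$.
\end{lemma}

\begin{lemma}\label{start}
Let $\mu$ be a measure on $X$, and let $v\in C(X)$ be such that $v\mu\neq0$. Then there exists $f\in A$ such that $\int|f|^{-1}\,d|\mu|<\infty$ and $\int vf^{-1}\,d\mu\neq0$.
\end{lemma}

\begin{proof}
By the Stone--Weierstrass theorem, the products $\bar gh$ with $g,h\in A$ span a dense subspace of $C(X)$. By polarization, so do the functions $|u|^2$ with $u\in A$. Hence $\int|u|^2v\,d\mu\neq0$ for some $u\in A$, and the image of $v\mu$ under $u$ is a nonzero measure on $\C$. Applying Lemma~\ref{transform} to this measure and to the image of $|\mu|$ shows that $f=u-\lambda$ has the stated properties for some $\lambda\in\C$.
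\end{proof}

\begin{lemma}\label{division}
Let $A$ be normal, and let $f\in A$ have no zeros on a closed set $K$. Then there exists $u\in A$ such that $fu=1$ on $K$.
\end{lemma}

\begin{proof}
The functions in the ideal $fA+I(K)$ have no common zero on the maximal ideal space, so this ideal contains $1$.
\end{proof}

\section{The proofs}

Although Theorem~\ref{synthesis} is contained in Theorem~\ref{cauchy}, it must be proved first, because Theorems~\ref{inner} and~\ref{cauchy} depend on it.

The overall plan is that of Malliavin (see \cite[Section~7.6]{Rudin}): find a function $f$ for which a ``derivative of the delta function of $f$'' makes sense as a bounded functional. In a uniform algebra the role of the delta function is played by $f^{-1}\mu$ with $\mu\perp A$, as in Bishop's work on rational approximation \cite{Bishop}, and the role of its derivative by $f^{-2}\mu$. The difficulty is that $|f|^{-2}$ need not be integrable. Replacing $f$ by a translate does not help, as Wermer's Swiss cheese without bounded point derivations shows \cite{Wermer}.

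The new step is to change the function and the measure together. By the classical duality for extremal problems, a nearly extremal function has nearly the largest permitted modulus on most of a norm-minimizing measure. We use this with a bound that jumps across a level set of $|f|$, and the jump opens a gap around zero in the values of the perturbed function.

\begin{lemma}\label{onestep}
Let $f\in A$, let $\tau$ be a measure on $X$, and let $\rho,\eta>0$. Then there exist $h\in A$ and a measure $\tau'$ on $X$ such that
\[ \|h\|\leq4\rho,\qquad \tau'-\tau\perp A,\qquad \|\tau'\|\leq4\|\tau\|, \]
and
\[ |\tau'|\bigl(\{|f+h|<\rho\}\bigr)<\eta. \]
\end{lemma}

\begin{proof}
Let $Y=\{|f|\geq2\rho\}$, and define a norm on $A$ by
\[ N(g)=\max\bigl\{\|g\|/(4\rho),\ \|g\|_Y/\rho\bigr\}. \]
Let $c$ be the norm, relative to $N$, of the functional $g\mapsto\int g\,d\tau$ on $A$. Then $c\leq4\rho\|\tau\|$. The map $g\mapsto\bigl(g/(4\rho),\,g|_Y/\rho\bigr)$ embeds $(A,N)$ isometrically in the space of continuous functions on the disjoint union of $X$ and $Y$. By the Hahn--Banach and Riesz theorems, there are therefore measures $\alpha$ on $X$ and $\beta$ on $Y$ such that
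\[ \alpha+\beta-\tau\perp A\qquad\hbox{and}\qquad 4\rho\|\alpha\|+\rho\|\beta\|=c. \]
Set $\tau'=\alpha+\beta$. Then $\|\tau'\|\leq c/\rho\leq4\|\tau\|$.

Choose $h\in A$ with $N(h)\leq1$ and $\bigl|\int h\,d\tau\bigr|>c-\rho\eta$. Since $|h|\leq\rho$ on $Y$,
\[ \int|h|\,d|\alpha|+\rho\|\beta\|>4\rho\|\alpha\|+\rho\|\beta\|-\rho\eta. \]
Thus $\int(4\rho-|h|)\,d|\alpha|<\rho\eta$. The integrand is nonnegative, so
\[ |\alpha|\bigl(\{|h|<3\rho\}\bigr)<\eta. \]
On $Y$ we have $|f+h|\geq2\rho-\rho=\rho$. Hence the set $\{|f+h|<\rho\}$ is disjoint from $Y$. It is therefore $|\beta|$-null, and it is contained in $\{|h|<3\rho\}$ because $|f|<2\rho$ off $Y$. The last assertion follows.
\end{proof}

The point of the lemma is that $\eta$ can be chosen independently of $\rho$, so the leftover mass can be dealt with at a smaller scale.

\begin{lemma}\label{displace}
Let $f_0\in A$, let $\tau$ be a measure on $X$, and let $\rho>0$. Let $\omega\colon(0,\infty)\to(0,\infty)$ be nonincreasing, and put $\omega(0)=\infty$. Then there exist $f\in A$ and a measure $\sigma$ on $X$ such that
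\[ \|f-f_0\|\leq5\rho,\qquad \sigma-\tau\perp A,\qquad \int\omega(|f|)\,d|\sigma|\leq5\,\omega(\rho/2)\,\|\tau\|. \]
\end{lemma}

\begin{proof}
We may assume that $\tau\neq0$. For $j\geq1$ let $\rho_j=10^{1-j}\rho$, and choose numbers $\eta_j>0$ such that
\begin{equation}\label{etas}
\sum_{j=1}^\infty4\eta_j\,\omega(\rho_{j+1}/2)\leq\omega(\rho/2)\,\|\tau\|.
\end{equation}
Since $\omega$ is nonincreasing, (\ref{etas}) implies that $\sum\eta_j<\infty$.

Put $\tau_0=\tau$. Given $f_{j-1}$ and $\tau_{j-1}$, apply Lemma~\ref{onestep} to them with the parameters $\rho_j$ and $\eta_j$ to obtain $h$ and $\tau'$. Set $f_j=f_{j-1}+h$. Write $\tau'=\sigma_j+\tau_j$, where $\sigma_j$ and $\tau_j$ are the restrictions of $\tau'$ to $\{|f_j|\geq\rho_j\}$ and $\{|f_j|<\rho_j\}$ respectively. Then
\[ \|f_j-f_{j-1}\|\leq4\rho_j,\qquad \|\sigma_j\|\leq4\|\tau_{j-1}\|,\qquad \|\tau_j\|<\eta_j, \]
and, by induction,
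\begin{equation}\label{partial}
\sigma_1+\cdots+\sigma_j+\tau_j-\tau\perp A.
\end{equation}

The functions $f_j$ converge uniformly to a function $f\in A$, and
\[ \|f-f_0\|\leq\tfrac{40}{9}\rho<5\rho,\qquad \|f-f_j\|\leq\tfrac49\rho_j<\tfrac12\rho_j\quad(j\geq1). \]
In particular, $\sigma_j$ is concentrated on $\{|f|\geq\rho_j/2\}$. The series $\sigma=\sum_{j=1}^\infty\sigma_j$ converges in norm, and letting $j\to\infty$ in (\ref{partial}) gives $\sigma-\tau\perp A$. Finally,
\begin{align*}
\int\omega(|f|)\,d|\sigma|&\leq\sum_{j=1}^\infty\omega(\rho_j/2)\,\|\sigma_j\|\\
&\leq4\,\omega(\rho/2)\,\|\tau\|+\sum_{j=1}^\infty4\eta_j\,\omega(\rho_{j+1}/2),
\end{align*}
which is at most $5\,\omega(\rho/2)\|\tau\|$ by (\ref{etas}).
\end{proof}

We can now improve the integrability of $1/f$ from the first power to all powers while hardly changing the measure $f^{-1}\mu$.

\begin{lemma}\label{allpowers}
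Let $f_0\in A$ and $\mu_0\perp A$ satisfy $\int|f_0|^{-1}\,d|\mu_0|<\infty$, and let $\varepsilon>0$. Then there exist $f\in A$ and $\mu\perp A$ such that
\[ \int|f|^{-n}\,d|\mu|<\infty\ \hbox{ for all $n\geq1$,}\qquad\hbox{and}\qquad \bigl\|f^{-1}\mu-f_0^{-1}\mu_0\bigr\|<\varepsilon. \]
\end{lemma}

\begin{proof}
For $\rho>0$ let $S_\rho=\{|f_0|<10\rho\}$ and
\[ \delta(\rho)=\int_{S_\rho}|f_0|^{-1}\,d|\mu_0|. \]
Then $\delta(\rho)\to0$ as $\rho\to0$. Let $\tau$ be the restriction of $\mu_0$ to $S_\rho$, so that $\|\tau\|\leq10\rho\,\delta(\rho)$. Lemma~\ref{displace}, applied with $\omega(t)=t^{-1}e^{\rho/t}$, yields $f\in A$ and a measure $\sigma$ with $\|f-f_0\|\leq5\rho$, with $\sigma-\tau\perp A$, and with
\begin{equation}\label{sigma}
\int|f|^{-1}e^{\rho/|f|}\,d|\sigma|\leq5\cdot\frac{2e^2}{\rho}\cdot10\rho\,\delta(\rho)=100e^2\,\delta(\rho).
\end{equation}
Set $\mu=(\mu_0-\tau)+\sigma$. Then $\mu\perp A$.

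The measure $\mu_0-\tau$ is concentrated on $X\setminus S_\rho$, where $|f|\geq|f_0|/2\geq5\rho$. Together with (\ref{sigma}), this shows that $|f|^{-n}$ is $|\mu|$-integrable for every $n$. On $X\setminus S_\rho$ we also have
\[ |f^{-1}-f_0^{-1}|\leq10\rho\,|f_0|^{-2}\leq|f_0|^{-1}. \]
Consequently,
\[ \bigl\|f^{-1}\mu-f_0^{-1}\mu_0\bigr\|\leq(100e^2+1)\,\delta(\rho)+\int_{X\setminus S_\rho}10\rho\,|f_0|^{-2}\,d|\mu_0|. \]
The last integral tends to zero with $\rho$ by dominated convergence, so it suffices to take $\rho$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{synthesis}]
Since $A$ is nontrivial, there is a nonzero measure $\mu_0\perp A$. By Lemma~\ref{start} with $v=1$, followed by Lemma~\ref{allpowers}, there exist $f\in A$ and $\mu\perp A$ such that
\begin{equation}\label{key}
\int|f|^{-n}\,d|\mu|<\infty\ \hbox{ for all $n\geq1$,}\qquad\hbox{and}\qquad\int f^{-1}\,d\mu\neq0.
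\end{equation}
For each $n$ the formula $\phi_n(g)=\int g\,f^{-n-1}\,d\mu$ defines a bounded linear functional on $A$. For $g\in A$,
\[ \phi_n(f^{n+1}g)=\int g\,d\mu=0,\qquad\hbox{whereas}\qquad\phi_n(f^n)=\int f^{-1}\,d\mu\neq0. \]
Thus $f^n\notin\overline{f^{n+1}A}$, and the ideals $\overline{f^nA}$ decrease strictly.

Every maximal ideal that contains $f^2$ contains $f$. Hence $\overline{f^2A}$ is not an intersection of maximal ideals. That $C(X)$ has spectral synthesis is classical.
\end{proof}

The function $\theta$ in the next proof is an abstract Ahlfors function. Extremal functions of this kind have been used before in the Banach space theory of uniform algebras; see \cite{Kislyakov} and the survey \cite{GK}. What Theorem~\ref{synthesis} supplies is a functional on an ideal that vanishes exactly on products.

\begin{proof}[Proof of Theorem~\ref{inner}]
With $f$ and $\phi_1$ as in the preceding proof, let $I=\overline{fA}$. The restriction of $\phi_1$ to $I$ is nonzero. It annihilates the product of any two elements of $I$, because such a product lies in $\overline{f^2A}$. Normalize this restriction to have norm one, and represent it on $I$ by a measure $\nu$ with $\|\nu\|=1$. Write $\nu=\bar\theta m$, where $m=|\nu|$ and $|\theta|=1$.

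Choose $h_k\in I$ with $\|h_k\|\leq1$ and $\int h_k\,d\nu\to1$. Then
\[ \int|h_k-\theta|^2\,dm\leq2-2\operatorname{Re}\int h_k\,d\nu\to0. \]
For $g\in A$, the function $h_k^2g$ is a product of two elements of $I$, and so
\[ \int\theta g\,dm=\int\theta^2g\,d\nu=\lim_{k\to\infty}\int h_k^2g\,d\nu=0.\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cauchy}]
Let $r=\sup_nr_n$, so that $r<1$. For $t>0$ define
\[ \omega_0(t)=\sup_{n\geq1}r_n^n\,t^{-n-1}\qquad\hbox{and}\qquad\omega(t)=\omega_0(t)+t^{-1}. \]
These functions are nonincreasing, and they are finite because $r_n\to0$. Also $\omega_0(t)\leq r/t^2$ for $t\geq r$. Fix $\rho>0$ so small that the number $s=1-11\rho$ satisfies
\begin{equation}\label{rho}
s\geq r\qquad\hbox{and}\qquad r/s^2<1-11\rho/s.
\end{equation}

Let $m$, $\theta$, and $h_k$ be as in Theorem~\ref{inner}. Put $Y_k=\{|h_k-\theta|>\rho\}$ and $\varepsilon_k=5\,\omega(\rho/2)\,m(Y_k)$. Both $m(Y_k)$ and $\varepsilon_k$ tend to zero. For a given $k$, apply Lemma~\ref{displace} with $f_0=(1-5\rho)h_k$ and with $\tau$ the restriction of $\theta m$ to $Y_k$. We obtain $f\in A$ with $\|f\|\leq1$ and a measure $\sigma$ with $\int\omega(|f|)\,d|\sigma|\leq\varepsilon_k$, such that the measure
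\[ \mu=(\theta m-\tau)+\sigma \]
annihilates $A$. Off $Y_k$ we have $|f-\theta|\leq11\rho$, and hence $|f|\geq s$ and $|\theta/f-1|\leq11\rho/s$. Therefore,
\[ \int\omega_0(|f|)\,d|\mu|\leq r/s^2+\varepsilon_k \]
and
\[ \Bigl|\int f^{-1}\,d\mu\Bigr|\geq(1-11\rho/s)\bigl(1-m(Y_k)\bigr)-\varepsilon_k. \]
By (\ref{rho}) we can choose $k$ so large that the number $c=\bigl|\int f^{-1}\,d\mu\bigr|$ exceeds $\int\omega_0(|f|)\,d|\mu|$. Then for $g\in A$ and $n\geq1$,
\[ c=\Bigl|\int(f^n-f^{n+1}g)\,f^{-n-1}\,d\mu\Bigr|\leq\|f^n-f^{n+1}g\|\,r_n^{-n}\,c. \]
This proves (\ref{cauchy-ineq}). Since $0<\|f\|\leq1$, the inequalities persist when $f$ is replaced by $f/\|f\|$.

Now suppose that $A$ is normal, and let $f\in A$ and $t>0$ be arbitrary. By Lemma~\ref{division} there is $u\in A$ with $fu=1$ on $\{|f|\geq t\}$. Then
\[ \|f^n-f^{n+1}u\|\leq t^n\,\|1-fu\|\qquad(n\geq1). \]
Hence $\dist(f^n,f^{n+1}A)^{1/n}\to0$, which gives the last assertion.
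\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
Let $U$ be an open set that meets the essential set. Then $U$ contains a point $y$ of the support of some measure $\mu_0\perp A$. Choose $v\in A$ with $v(y)=1$ and $\supp v\subset U$. Then $v\mu_0\neq0$, so Lemmas~\ref{start} and~\ref{allpowers} give $f\in A$ and $\mu\perp A$ with
\[ \int|f|^{-2}\,d|\mu|<\infty\qquad\hbox{and}\qquad\int vf^{-1}\,d\mu\neq0. \]
Let $E=\{f=0\}\cap\supp v$, a compact subset of $U$. If $g\in J(E)$, then $f$ has no zeros on $\supp(vg)$, and hence $vg\in f^2A$ by Lemma~\ref{division}. Thus the bounded functional $g\mapsto\int gvf^{-2}\,d\mu$ annihilates $J(E)$. It does not annihilate $f$, which lies in $I(E)$. So $E$ is not a set of synthesis.

Conversely, let $E$ be a compact set disjoint from the essential set, let $g\in I(E)$, and let $\varepsilon>0$. Choose a continuous function $\chi\colon X\to[0,1]$ that equals $1$ near $E$ and vanishes on the essential set and on $\{|g|\geq\varepsilon\}$. Then $\chi g\in A$, and $g-\chi g$ is an element of $J(E)$ within $\varepsilon$ of $g$.
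\end{proof}

\begin{proof}[Proof of Corollary~\ref{amenable}]
We begin with the derivation used by Sheinberg. Suppose that $A$ is nontrivial, and take $f$ and $\mu$ satisfying (\ref{key}). Let $A$ act by multiplication on $L=L^2(|\mu|)$, let $H$ be the closure of $A$ in $L$, and let $P$ be the orthogonal projection onto $H$. The bounded operators on $L$ that map $L$ into $H$ and vanish on $H$ form a weak-$*$ closed $A$-subbimodule of $B(L)$, and hence a dual bimodule. The formula $D(a)=aP-Pa$ defines a bounded derivation of $A$ into this bimodule.

If $A$ were approximately amenable, there would be operators $T_\alpha$ in the bimodule with $fT_\alpha-T_\alpha f\to D(f)$ in norm. The operators $P_\alpha=P-T_\alpha$ map $L$ into $H$, fix the constant function $1$, and satisfy $\|fP_\alpha-P_\alpha f\|\to0$. By (\ref{key}), the function $f^{-1}$ belongs to $L$. Setting $x_\alpha=P_\alpha(f^{-1})$, we obtain $x_\alpha\in H$ and $fx_\alpha\to1$ in $L$. Since $\mu$ annihilates $H$, and since $f^{-1}\in L$,
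\[ 0=\int x_\alpha\,d\mu=\int(fx_\alpha)\,f^{-1}\,d\mu\longrightarrow\int f^{-1}\,d\mu. \]
This contradicts (\ref{key}).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{bidual}]
Let $m$, $\theta$, and $h_k$ be as in Theorem~\ref{inner}.

(a) For $g\in A$ and $n\geq1$ we have
\begin{equation}\label{moments}
\int\theta^ng\,dm=\lim_{k\to\infty}\int\theta\,h_k^{n-1}g\,dm=0.
\end{equation}
Taking $g=1$ shows that $\theta$ carries $m$ to normalized arc length $\ell$ on $\T$. For $w\in L^1$, the functional $g\mapsto\int(w\circ\theta)\,g\,dm$ on $A$ therefore has norm at most $\|w\|_1$, and by (\ref{moments}) it is zero when $w\in H^1_0$. This defines a linear contraction $V\colon L^1/H^1_0\to A^*$.

Fix a free ultrafilter $\mathcal U$ on the positive integers. For $p\in A(\mathbb D)$ the function $p\circ h_k$ belongs to $A$ and has norm at most $\|p\|$. Hence the formula
\[ (R\psi)(p)=\lim_{\mathcal U}\psi(p\circ h_k) \]
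defines a linear contraction $R\colon A^*\to A(\mathbb D)^*$. Since $p\circ h_k\to p\circ\theta$ boundedly in $m$-measure,
\[ (RV[w])(p)=\int(w\circ\theta)(p\circ\theta)\,dm=\int_\T wp\,d\ell. \]
Thus if $Q$ denotes the contractive projection of $A(\mathbb D)^*$ onto $L^1/H^1_0$, then $QRV$ is the identity. It follows that $V$ is an isometry and that $VQR$ is a projection of norm one onto its range.

(b) Let $\Theta\in A^{**}$ be a weak-$*$ cluster point of $\{h_k\}$, and write $\pi=\pi_m$. Then $\pi(\Theta)=\theta$. Because $\theta m\perp A$,
\begin{equation}\label{orth}
\int\theta\,\pi(G)\,dm=0\quad\hbox{for every }G\in A^{**}.
\end{equation}
Suppose that $G\in A^{**}$ is invertible and $\|G-\Theta\|<1$. Put $u=\pi(G^{-1})$. Then $|1-\theta u|=|\pi(G)-\theta|\,|u|\leq|u|$ almost everywhere. But (\ref{orth}) gives
\[ \int|1-\theta u|^2\,dm=1+\int|u|^2\,dm, \]
a contradiction.

(c) Let $B$ be the norm closure of $\pi(A^{**})$ in $L^\infty(m)$. By (\ref{orth}), the function $\theta$ is not invertible in $B$, so $\chi(\theta)=0$ for some character $\chi$ of $B$. Let $x=\chi\circ\pi$, and let $K$ be the compact set of characters of $A^{**}$ of the form $y\circ\pi$ with $y$ a character of $L^\infty(m)$. The Gelfand transform of $\Theta$ vanishes at $x$ and has modulus one on $K$, so $x\notin K$. On the other hand,
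\[ |x(G)|\leq\|\pi(G)\|_\infty=\max_{z\in K}|z(G)|\quad\hbox{for every }G\in A^{**}. \]
Hence $x$ is not a generalized peak point.
\end{proof}

\end{document}
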